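# Topological groups with two conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct non-discrete Polish groups with exactly two conjugacy classes. Using small cancellation theory, we show that every countable torsion free acylindrically hyperbolic group embeds in such a group with open closure. We also prove a topological Higman–Neumann–Neumann theorem: a pro-countable group embeds in a non-discrete Polish group with two conjugacy classes if and only if it has no non-trivial compact subgroup. Finally, a non-discrete locally compact group with exactly $n$ conjugacy classes exists if and only if $n\ge 3$.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Extensions whose fibres are conjugacy classes. 4. Towers and their limits. 5. Locally compact groups. 6. Main theorem and applications.

## 1 Introduction

Higman, B. H. Neumann and H. Neumann [HNN] embedded every countable torsion free group in a countable group with two conjugacy classes. Osin [Osi10] showed that the larger group can be taken finitely generated. Hull then extended the small cancellation theory behind Osin's construction to acylindrically hyperbolic groups, with the following consequence.

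**Theorem 1.1** ([Hull, Theorem 1.12]). *Every countable torsion free acylindrically hyperbolic group has an infinite finitely generated quotient with two conjugacy classes.*

Glasner and Weiss [GW] asked whether such behaviour is compatible with a non-discrete topology, and specifically with a locally compact one. Combining Theorem 1.1 with work of Klyachko, Olshanskii and Osin [KOO], Hull obtained non-discrete Hausdorff groups with two conjugacy classes [Hull, Corollary 1.13]. These groups are countable, so by the Baire category theorem they are neither locally compact nor completely metrizable. In the other direction, Wesolek [Wes] proved that no non-trivial second countable locally compact group has a comeagre conjugacy class. This excludes second countable examples.

Many Polish groups do have a comeagre conjugacy class [KR]. The familiar ones, such as $\mathrm{Sym}(\mathbb N)$ and $\mathrm{Aut}(\mathbb Q,<)$, have continuum many other classes. Our main theorem shows that the comeagre class can contain every element except the identity.

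**Theorem 1.2.** *Let $\Gamma$ be a countable torsion free acylindrically hyperbolic group. There exist a Polish group $G$ and an embedding $\Gamma\le G$ with the following properties.*

*(a) $G$ is non-discrete and non-archimedean, and it has exactly two conjugacy classes.*

*(b) The closure $U$ of $\Gamma$ is open in $G$.*

*(c) $U$ has a basis of identity neighbourhoods consisting of open normal subgroups $U=V_0>V_1>\cdots$. The conjugacy classes of $U$ are $\{1\}$ and the sets $V_n\setminus V_{n+1}$, $n\geq 0$.*

We know of no earlier example of an uncountable Polish group with only countably many conjugacy classes. Taking $\Gamma=F_2$ gives an example $U$ which is topologically generated by two elements. By (c), $U$ has a complete bi-invariant ultrametric whose spheres about the identity are its conjugacy classes.

Since the non-archimedean Polish groups are the automorphism groups of countable structures, we obtain the following.

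**Corollary 1.3.** *There is a countable structure with continuum many automorphisms, in which any two non-trivial automorphisms are conjugate.*

Our second theorem is a topological form of the Higman–Neumann–Neumann embedding theorem, in which compact subgroups play the part of torsion. A topological group is *pro-countable* if it is the inverse limit of a sequence of countable discrete groups. Countable discrete groups and the Baer–Specker group $\mathbb Z^{\mathbb N}$ are examples.

**Theorem 1.4.** *For a pro-countable group $A$, the following are equivalent.*

*(a) $A$ has no non-trivial compact subgroup.*

*(b) $A$ is topologically isomorphic to a closed subgroup of a non-discrete, non-archimedean Polish group with exactly two conjugacy classes.*

*(c) $A$ admits a continuous injective homomorphism to an infinite Hausdorff topological group with exactly two conjugacy classes.*

We then return to the question of Glasner and Weiss as it was posed, without any countability assumption. The answer is negative, but one further conjugacy class is enough.

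**Theorem 1.5.** *Let $n$ be a positive integer. A non-discrete locally compact group with exactly $n$ conjugacy classes exists if and only if $n\ge 3$. For each $n\geq 3$ it can be chosen metrizable and totally disconnected.*

The difficulty in Theorem 1.2 is that an inductive construction has only countably many steps, while the completed group has uncountably many elements to account for. We arrange that the conjugacy class of each element is already decided in a countable quotient of an open subgroup. For this we use epimorphisms whose non-trivial fibres are single conjugacy classes under the kernel. Conjugacy lifts through a sequence of such maps by successive approximation, as in Hensel's lemma. A plain inverse limit would have many normal subgroups, so we enlarge each quotient before lifting it.

Several ingredients have precedents. The condition on fibres is the one satisfied by the kernel of a finite Frobenius group; compare Camina [Cam]. The alternation of HNN-extensions with small cancellation quotients in Proposition 3.2 is the method of [Osi10] and [Hull]. Minasyan [Min] used that method to construct normal subgroups with two conjugacy classes and prescribed quotients.

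Theorem 1.2 falls short of a full topological analogue of Theorem 1.1 in one respect. The group $G$ is an increasing union of proper open subgroups, so it is not topologically finitely generated, although $U$ is whenever $\Gamma$ is finitely generated. We do not know whether a non-discrete Polish group with two conjugacy classes can be topologically finitely generated, or connected.

Section 2 collects the results we quote. Section 3 constructs the epimorphisms described above, and Section 4 assembles them into Polish groups. Section 5 treats compact subgroups and proves Theorem 1.5. Theorems 1.2 and 1.4 are proved in Section 6, together with some applications.

## 2 Preliminaries

**Notation.** We write $g^t=t^{-1}gt$, and $\langle\!\langle g\rangle\!\rangle$ for the normal closure of $g$. The free group of countably infinite rank is denoted by $F_\infty$.

**Topological groups.** All topological groups are Hausdorff. A topological group is *Polish* if it is separable and completely metrizable. It is *non-archimedean* if its open subgroups form a basis of identity neighbourhoods. The non-archimedean Polish groups are, up to isomorphism, the automorphism groups of countable structures [BK, Section 1.5].

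We use the following form of the solution of Hilbert's fifth problem [MZ]: a locally compact group in which some identity neighbourhood contains no non-trivial subgroup is a Lie group.

**HNN-extensions.** We allow any set of stable letters. The next definition records how torsion behaves in the extensions we use.

**Definition 2.1.** A group $H$ containing $B$ is a *clean extension* of $B$ if the following hold.

(C1) Every element of finite order in $H$ is conjugate to an element of $B$.

(C2) Elements of finite order in $B$ which are conjugate in $H$ are conjugate in $B$.

A clean extension of a clean extension of $B$ is a clean extension of $B$. So is the union of an ascending chain of clean extensions of $B$. A clean extension of a torsion free group is torsion free.

**Lemma 2.2.** *Every HNN-extension $H$ of a group $B$ satisfies (C1). If all associated subgroups are torsion free, then $H$ is a clean extension of $B$. In particular, $B*F_\infty$ is a clean extension of $B$.*

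*Proof.* The group $H$ acts on its Bass–Serre tree without inversions and transitively on vertices, and $B$ is the stabilizer of a vertex $o$ [Ser]. An element of finite order fixes a vertex, which gives (C1).

If edge stabilizers are torsion free, a non-trivial element of finite order fixes exactly one vertex. Suppose that $a,b\in B$ are such elements and $a^h=b$. Then $a$ fixes both $o$ and $ho$, so $h\in B$. This proves (C2). The free product is the case of trivial associated subgroups. ∎

**Small cancellation.** A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a hyperbolic space. Following [Hull], a subgroup $S\le E$ is *suitable* if:

1. $E$ acts acylindrically on some hyperbolic Cayley graph of $E$, on which the action of $S$ is non-elementary;
2. $S$ normalizes no non-trivial finite subgroup of $E$.

A group with a suitable subgroup is acylindrically hyperbolic. When $E$ is torsion free, the second condition is automatic.

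**Lemma 2.3.** *Let $\Gamma$ be a torsion free acylindrically hyperbolic group and let $K$ be a non-trivial normal subgroup of $\Gamma$.*

*(a) $K$ is suitable in $\Gamma*F_\infty$.*

*(b) $K$ contains a non-trivial element which is not conjugate in $\Gamma$ to its square.*

*Proof.* By [Osi16, Theorem 1.2], $\Gamma$ acts acylindrically and non-elementarily on a hyperbolic Cayley graph. An infinite normal subgroup then also acts non-elementarily [Osi16, Section 7]. Hence $K$ is suitable in $\Gamma$.

A free factor is hyperbolically embedded [DGO], and a suitable subgroup of a hyperbolically embedded subgroup is suitable in the whole group [Hull, Lemma 5.9]. This gives (a).

The subgroup $K$ contains a loxodromic element. That element and its square have different translation lengths, which gives (b). ∎

We need two further results of Hull, which we state for torsion free groups.

**Theorem 2.4** ([Hull, Proposition 6.2 and Theorem 7.1]). *Let $E$ be a torsion free group with a suitable subgroup $S$.*

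*(a) For all non-trivial $g,h\in E$, the subgroup $S$ is suitable in $\langle E,t\mid g^t=h\rangle$.*

*(b) For every $u\in E$ and every finite set $F\subseteq E$, there exists $s\in S$ such that the group $\overline E=E/\langle\!\langle u^{-1}s\rangle\!\rangle$ is torsion free, the quotient map is injective on $F$, and the image of $S$ is suitable in $\overline E$.*

The form of the kernel in (b) comes from the proof of [Hull, Theorem 7.1]. There the quotient is defined by a single relator $u^{-1}h_1^{m_1}h_2^{l_1}\cdots h_1^{m_n}h_2^{l_n}$ with $h_1,h_2\in S$.

## 3 Extensions whose fibres are conjugacy classes

Call an epimorphism $\pi\colon R\to Q$ *fusing* if $\ker\pi\ne\{1\}$ and any two elements of infinite order in $R$ with the same image are conjugate by an element of $\ker \pi$. We allow the common image to be trivial.

**Lemma 3.1.** *Let $\beta\colon B\to Q$ be a homomorphism of countable groups. Then $B$ has a countable clean extension $R$ such that $\beta$ extends to a fusing epimorphism $R\to Q$.*

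*In particular, every countable group has a countable clean extension in which all elements of infinite order are conjugate.*

*Proof.* Put $H_0=B*F_\infty$. Extend $\beta$ to an epimorphism $H_0\to Q$ which sends at least one free generator to $1$.

Suppose that $H_k\to Q$ has been defined. For each ordered pair $(g,h)$ of elements of infinite order in $H_k$ with the same image in $Q$, adjoin a stable letter $t$ with the relation $g^t=h$. Call the resulting group $H_{k+1}$. The map to $Q$ extends to $H_{k+1}$ by sending all the new letters to $1$.

By Lemma 2.2, $R=\bigcup_k H_k$ is a countable clean extension of $B$. The map $R\to Q$ is fusing by construction. For the last assertion, take $Q=\{1\}$. ∎

Small cancellation allows us to take the whole kernel from a given acylindrically hyperbolic group.

**Proposition 3.2.** *Let $\Gamma$ be a countable torsion free acylindrically hyperbolic group, and let $F\subseteq\Gamma$ be finite. Let $\varphi\colon\Gamma\to Q$ be a homomorphism with non-trivial kernel to a countable group $Q$. Then there exist a countable torsion free group $R$, a fusing epimorphism $\pi\colon R\to Q$, and a homomorphism $\psi\colon \Gamma\to R$ such that:*

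*(a) $\pi\psi=\varphi$;*

*(b) $\psi$ is injective on $F$;*

*(c) $\ker\pi=\psi(\ker\varphi)$;*

*(d) $\ker\psi\neq\{1\}$.*

*Proof.* Let $K=\ker\varphi$. Enlarging $F$, we may assume that it contains $1$ and a non-trivial element of $K$. Put $E_0=\Gamma*F_\infty$, and extend $\varphi$ to an epimorphism $\rho_0\colon E_0\to Q$. Enumerate as $(g_k,h_k)$, $k\geq 0$, all pairs of elements of $E_0$ with $\rho_0(g_k)=\rho_0(h_k)$.

We construct epimorphisms $E_0\to E_1\to E_2\to\cdots$ with the following properties for every $k$.

1. $E_k$ is torsion free, and the image $S_k$ of $K$ is suitable in $E_k$.
2. The map $E_0\to E_k$ is injective on $F$.
3. $\rho_0$ factors through an epimorphism $\rho_k\colon E_k\to Q$.

For $k=0$ these hold by Lemma 2.3(a). Note that $S_k\le\ker\rho_k$. Given $E_k$, we construct $E_{k+1}$ in two steps, keeping the names $g_k,h_k$ for their images in each group that occurs.

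*Step 1.* If $g_k$ or $h_k$ is trivial in $E_k$, put $E'=E_k$. Otherwise consider
$$
L=\langle E_k,t\mid g_k^{\,t}=h_k\rangle .
$$
This group is torsion free by Lemma 2.2, and $S_k$ is suitable in it by Theorem 2.4(a). Since $g_k$ and $h_k$ have the same image in $Q$, the map $\rho_k$ extends to $L$ with $t\mapsto 1$.

Apply Theorem 2.4(b) to $L$, with $u=t$ and with the image of $F$ as the finite set. We obtain $E'=L/\langle\!\langle t^{-1}s\rangle\!\rangle$ for some $s\in S_k$. The relator $t^{-1}s$ has trivial image in $Q$, so the map to $Q$ descends to $E'$. The map $E_k\to E'$ is surjective, because $t=s$ in $E'$. Thus $E'$ has properties 1–3, and in $E'$ an element of the image of $K$ conjugates $g_k$ to $h_k$.

*Step 2.* Apply Theorem 2.4(b) to $E'$, with $u=g_k^{-1}h_k$ and again with the image of $F$ as the finite set. Call the quotient $E_{k+1}$. The new relator also has trivial image in $Q$. Hence $E_{k+1}$ has properties 1–3, and $g_k^{-1}h_k\in S_{k+1}$.

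Let $R$ be the direct limit of the groups $E_k$. Let $\pi\colon R\to Q$ and $\psi\colon\Gamma\to R$ be the induced maps. Any equality in $R$ already holds in some $E_k$. Therefore $R$ is torsion free and (b) holds. Property (a) is immediate.

An element of $\ker\pi$ is the image of some $h\in\ker\rho_0$, and the pair $(1,h)$ occurs in our enumeration. Step 2 shows that this element lies in $\psi(K)$. The reverse inclusion follows from (a), so (c) holds. By the choice of $F$, the group $\psi(K)$ is non-trivial.

Two non-trivial elements of $R$ with the same image in $Q$ are the images of some pair $(g_k,h_k)$. Both members of this pair are non-trivial in $E_k$, so by Step 1 they are conjugate in $R$ by an element of $\psi(K)$. Hence $\pi$ is fusing.

Finally, if $\psi$ were injective, all non-trivial elements of $K$ would be conjugate in $K$. This contradicts Lemma 2.3(b), and proves (d). ∎

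Part (d) is what allows the proposition to be applied repeatedly.

## 4 Towers and their limits

**Definition 4.1.** A *tower* consists of the group $Q_0=\{1\}$, countable groups $R_n\le Q_n$ for $n\ge1$, and epimorphisms $\pi_n\colon R_n\to Q_{n-1}$, such that:

(T1) each $\pi_n$ is fusing;

(T2) in each $Q_n$, all elements of infinite order are conjugate.

We write $N_n=\ker\pi_n$. A tower alternates surjections and inclusions:
$$
Q_0\twoheadleftarrow R_1\le Q_1\twoheadleftarrow R_2\le Q_2\twoheadleftarrow R_3\le\cdots .
$$

Fix a tower, and give each $Q_n$ the discrete topology. For $n\ge0$ define
$$
U_n=\Big\{(x_m)_{m\ge n}\in\prod_{m\ge n}Q_m\ \Big|\ x_m\in R_m\text{ and }\pi_m(x_m)=x_{m-1}\text{ for all }m>n\Big\}.
$$
This is a closed subgroup of a countable product of countable discrete groups, so it is Polish.

Deleting the first coordinate gives a homomorphism $U_n\to U_{n+1}$. It is injective, since $x_{n+1}$ determines $x_n$. It is a homeomorphism onto the open subgroup $\{x\in U_{n+1}\mid x_{n+1}\in R_{n+1}\}$. We regard these maps as inclusions, and call
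$$
G=\bigcup_{n\ge0}U_n
$$
the *limit* of the tower. We give $G$ the topology in which each $U_n$ is an open subspace. For each $x\in G$, the coordinate $x_n$ is defined for all sufficiently large $n$. Finally, put
$$
V_n=\{x\in U_n\mid x_n=1\}.
$$
Then $V_n$ is normal in $U_n$, and $U_0=V_0\ge V_1\ge V_2\ge\cdots$.

**Lemma 4.2.** *The limit $G$ is a non-discrete, non-archimedean Polish group, and the subgroups $V_n$ form a basis of identity neighbourhoods. The map $x\mapsto x_n$ induces isomorphisms $U_n/V_n\cong Q_n$ and, for $n\geq 1$, $V_{n-1}/V_n\cong N_n$.*

*Proof.* Any two elements of $G$ lie in one of the open subgroups $U_n$, so $G$ is a topological group. The subgroups $V_n$ form a basis of identity neighbourhoods in $U_0$, and hence in $G$.

Since every $\pi_m$ is surjective, each element of $Q_n$ is the first coordinate of an element of $U_n$. This gives the first isomorphism. An element $x\in U_n$ lies in $V_{n-1}$ exactly when $x_n\in N_n$, which gives the second.

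Each $U_n$ is separable, so the open subgroup $U_0$ has countable index in $G$. Thus $G$ is a countable topological sum of copies of the Polish space $U_0$, and is Polish. It is non-discrete because every $N_n$ is non-trivial. ∎

The next lemma controls the uncountably many elements created by passing to the limit.

**Lemma 4.3.** *Let $x,y\in U_n$. If $x_n=y_n$ and this element has infinite order, then $x^d=y$ for some $d\in V_n$.*

*Proof.* For $m\ge n$ the coordinate $y_m$ has infinite order, because it is carried to $y_n$ by a sequence of homomorphisms.

Suppose that $z\in U_n$ and $z_m=y_m$ for some $m\ge n$. Then $z_{m+1}$ and $y_{m+1}$ lie in $R_{m+1}$, have the same image under $\pi_{m+1}$, and have infinite order. By (T1), an element of $N_{m+1}$ conjugates $z_{m+1}$ to $y_{m+1}$. By Lemma 4.2, this element is the $(m+1)$-st coordinate of some $c\in V_m$. Then $z^c\in U_n$ and $(z^c)_{m+1}=y_{m+1}$.

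Starting from $z=x$ and $m=n$, we obtain elements $c^{(m)}\in V_m$, $m\ge n$, such that the products
$$
d^{(m)}=c^{(n)}c^{(n+1)}\cdots c^{(m)}\in V_n
$$
have the following property: $x^{d^{(m)}}$ and $y$ agree in coordinate $m+1$, and hence in all coordinates from $n$ to $m+1$.

The coordinates of $c^{(m)}$ with index at most $m$ are trivial. Hence each coordinate of $d^{(m)}$ is eventually constant, and $d^{(m)}$ converges to an element $d\in V_n$. The elements $x^d$ and $y$ agree in every coordinate. ∎

Call $x\in G$ *visible* if some coordinate of $x$ has infinite order. In that case, all later coordinates have infinite order as well.

**Proposition 4.4.** *Let $G$ be the limit of a tower.*

*(a) Any two visible elements of $G$ are conjugate.*

*(b) If all the groups $Q_n$ are torsion free, then $G$ has exactly two conjugacy classes, and the conjugacy classes of $U_0$ are $\{1\}$ and the sets $V_n\setminus V_{n+1}$.*

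*Proof.* (a) Let $x,y$ be visible. Choose $n$ such that $x,y\in U_n$ and both $x_n$ and $y_n$ have infinite order. By (T2), an element of $Q_n$ conjugates $x_n$ to $y_n$. Lift it to $c\in U_n$. Lemma 4.3 now applies to $x^c$ and $y$.

(b) Every non-trivial element of $G$ has a non-trivial coordinate, and is therefore visible. So the first assertion follows from (a).

Each $V_n$ is normal in $U_0$, so the sets $V_n\setminus V_{n+1}$ are invariant under conjugation in $U_0$. They are non-empty and partition $U_0\setminus\{1\}$. Let $x,y\in V_n\setminus V_{n+1}$. Then $x_{n+1}$ and $y_{n+1}$ are non-trivial elements of $N_{n+1}$, so by (T1) they are conjugate in $N_{n+1}$. Lift a conjugating element to $c\in V_n$. By Lemma 4.3, $x^c$ and $y$ are conjugate by an element of $V_{n+1}$. ∎

## 5 Locally compact groups

We begin with an obstruction which holds for every group topology.

**Proposition 5.1.** *An infinite topological group with exactly two conjugacy classes has no non-trivial compact subgroup.*

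*Proof.* Let $G$ be such a group. We first recall why $G$ is torsion free. Otherwise all non-trivial elements have the same prime order $p$. If $p=2$, then $G$ is abelian and has order $2$. If $p$ is odd, choose $g\ne1$ and $t$ with $g^t=g^{-1}$. Since $t^p=1$, we get $g=g^{-1}$, which is impossible.

Suppose that $G$ has a non-trivial compact subgroup. All non-trivial elements are conjugate, so every cyclic subgroup of $G$ has compact closure. Let $C$ be the closure of a non-trivial cyclic subgroup.

The Pontryagin dual of $C$ is a non-trivial discrete abelian group. It therefore has a non-trivial homomorphism to the Prüfer $p$-group for some prime $p$. The image is either a finite cyclic group or the whole Prüfer group. By duality, $C$ contains either a non-trivial finite subgroup or a closed subgroup $P$ isomorphic to the group $\mathbb Z_p$ of $p$-adic integers. The first case is impossible, as $G$ is torsion free.

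Let $h$ be a topological generator of $P$. The subgroup $P^p$ of $p$-th powers is compact and does not contain $h$. Choose $t\in G$ with $h^t=h^p$. Then
$$
t^{-k}ht^k=h^{p^k}\in P^p\qquad\text{for all }k\ge1 .
$$
The closure of $\{t^k\mid k\ge1\}$ is a compact subsemigroup of a topological group. It is therefore a subgroup, and contains $1$. By continuity, $h\in P^p$, a contradiction. ∎

**Proposition 5.2.** *A locally compact group with exactly two conjugacy classes is discrete.*

*Proof.* Suppose that $G$ is a non-discrete example. Then $G$ is infinite, simple and non-abelian.

A subgroup contained in a compact identity neighbourhood has compact closure, so it is trivial by Proposition 5.1. Hence $G$ is a Lie group, of some dimension $d>0$. Since $G$ is simple, it is connected and has trivial centre. Its adjoint representation is therefore faithful.

The characteristic polynomial of $\mathrm{Ad}(g)$ is a continuous class function of $g$. It is constant on the dense subset $G\setminus\{1\}$, so it equals $(X-1)^d$ for every $g$. By Kolchin's theorem, a linear group consisting of unipotent matrices is nilpotent. Thus $G$ is nilpotent, contradicting the triviality of its centre. ∎

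The argument for Proposition 5.1 used that $G$ is torsion free. Once torsion is permitted, a compact open subgroup can be retained.

**Proposition 5.3.** *For every $n\ge3$ there is a non-discrete, metrizable, totally disconnected, locally compact group with exactly $n$ conjugacy classes.*

*Proof.* Let $W=(\mathbb Z/2\mathbb Z)^{\mathbb N}$ with its product topology, and put $G_0=W\times\mathbb Z/2^{n-2}\mathbb Z$. We construct abstract groups $G_0\le G_1\le\cdots$ such that:

1. every element of $G_k$ centralizes an open subgroup of $W$;
2. the finite orders of elements of $G_k$ are exactly $1,2,4,\dots,2^{n-2}$.

Both properties hold for $k=0$. Given $G_k$, let $(g,h)$ be any pair of non-trivial elements of $G_k$ of the same order. The groups $\langle g\rangle\cap W$ and $\langle h\rangle\cap W$ are cyclic of exponent at most $2$, so they are finite. By property 1, there is an open subgroup $W_{g,h}\le W$ which is centralized by $g$ and $h$ and meets both $\langle g\rangle$ and $\langle h\rangle$ trivially. Consequently there is an isomorphism
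$$
\langle g\rangle\times W_{g,h}\longrightarrow\langle h\rangle\times W_{g,h}
$$
between subgroups of $G_k$ which sends $g$ to $h$ and is the identity on $W_{g,h}$.

Let $G_{k+1}$ be the HNN-extension of $G_k$ with one stable letter for each of these isomorphisms. The elements which centralize an open subgroup of $W$ form a subgroup of $G_{k+1}$. This subgroup contains $G_k$ and all stable letters, so property 1 persists. Property 2 persists by Lemma 2.2.

In $G=\bigcup_kG_k$, two elements are conjugate if and only if they have the same order. There are $n-1$ finite orders, and the stable letters have infinite order. Hence $G$ has exactly $n$ conjugacy classes.

By property 1, for each $g\in G$ and each open subgroup $W'\le W$, there is an open subgroup $W''\le W$ with $g^{-1}W''g\le W'$. So the open subgroups of $W$ form a basis of identity neighbourhoods for a group topology on $G$. In this topology $W$ is a compact open subgroup with its original topology, which gives the remaining assertions. ∎

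A group with one conjugacy class is trivial, so Propositions 5.2 and 5.3 together prove Theorem 1.5.

## 6 Main theorem and applications

*Proof of Theorem 1.2.* Let $F_1\subseteq F_2\subseteq\cdots$ be finite sets with union $\Gamma$. We construct a tower of torsion free groups, together with homomorphisms $\varphi_n\colon\Gamma\to Q_n$ having non-trivial kernels. We begin with the trivial map $\varphi_0\colon\Gamma\to Q_0=\{1\}$.

Given $\varphi_{n-1}$, apply Proposition 3.2 to $\varphi_{n-1}$ and $F_n$. This gives a countable torsion free group $R_n$, a fusing epimorphism $\pi_n\colon R_n\to Q_{n-1}$, and a homomorphism $\varphi_n\colon \Gamma\to R_n$. The map $\varphi_n$ has non-trivial kernel, is injective on $F_n$, and satisfies
$$
\pi_n\varphi_n=\varphi_{n-1},\qquad N_n\le\varphi_n(\Gamma). \tag{1}
$$
By Lemma 3.1, $R_n$ has a countable clean extension $Q_n$ in which all elements of infinite order are conjugate. This group is torsion free. Regarding $\varphi_n$ as a map to $Q_n$ completes the inductive step.

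Let $G$ be the limit of the tower. Part (a) follows from Lemma 4.2 and Proposition 4.4(b).

By (1), the formula $\varphi(g)=(\varphi_n(g))_{n\ge0}$ defines a homomorphism $\varphi\colon\Gamma\to U_0$. It is injective, because $\varphi_n$ is injective on $F_n$. We claim that $x_n\in\varphi_n(\Gamma)$ for all $x\in U_0$ and all $n$. This is trivial for $n=0$. If it holds for $n-1$, then (1) gives
$$
x_n\in\pi_n^{-1}\big(\varphi_{n-1}(\Gamma)\big)=\varphi_n(\Gamma)N_n=\varphi_n(\Gamma).
$$
Thus $\varphi(\Gamma)$ meets every coset of $V_n$ in $U_0$, for every $n$. Its closure is therefore the open subgroup $U_0$, which proves (b). Part (c) follows from Lemma 4.2 and Proposition 4.4(b). ∎

A non-discrete Polish group has no isolated points, and so has the cardinality of the continuum. Corollary 1.3 follows.

**Embedding pro-countable groups.** The countable quotients of the group $A$ in Theorem 1.4 may have torsion even when $A$ has no non-trivial compact subgroup. This is the reason for condition (C2) in Definition 2.1.

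*Proof of Theorem 1.4.* Clearly (b) implies (c), and (c) implies (a) by Proposition 5.1.

Assume (a). Write $A=\varprojlim A_n$, where the groups $A_n$ are countable, $A_0=\{1\}$, and the maps $\beta_n\colon A_n\to A_{n-1}$ are surjective. If every coordinate of $a=(a_n)\in A$ has finite order, then $a$ lies in the compact subgroup $A\cap\prod_n\langle a_n\rangle$. Hence:

$(*)$ *the identity is the only element of $A$ all of whose coordinates have finite order.*

We construct a tower in which $A_n\le R_n\le Q_n$, both $R_n$ and $Q_n$ are clean extensions of $A_n$, and $\pi_n$ extends $\beta_n$. Given $Q_{n-1}$, apply Lemma 3.1 to the map $A_n\to A_{n-1}\le Q_{n-1}$ to obtain $R_n$ and $\pi_n$. Then apply the last assertion of that lemma to $R_n$ to obtain $Q_n$.

Let $G$ be the limit. The inclusions $A_n\le Q_n$ identify $A$ topologically with the closed subgroup $U_0\cap\prod_nA_n$ of $G$. By Lemma 4.2 and Proposition 4.4(a), it remains to show that every non-trivial element of $G$ is visible.

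Suppose that $x\in U_n$ and that $x_m$ has finite order for every $m\ge n$. We choose elements $a_m\in A_m$, $m\geq n$, such that $a_m$ is conjugate to $x_m$ in $Q_m$ and $\beta_{m+1}(a_{m+1})=a_m$. The element $a_n$ exists by (C1).

Suppose that $a_m$ has been chosen. By (C1), $x_{m+1}$ is conjugate in $R_{m+1}$ to some $b\in A_{m+1}$. Applying $\pi_{m+1}$, we see that $\beta_{m+1}(b)$ is conjugate in $Q_m$ to $x_m$, and hence to $a_m$. By (C2), there exists $c\in A_m$ with $\beta_{m+1}(b)^c=a_m$. Lift $c$ to $\tilde c\in A_{m+1}$ and put $a_{m+1}=b^{\tilde c}$.

The sequence $(a_m)_{m\geq n}$ determines an element of $A$ all of whose coordinates have finite order. By $(*)$, every $a_m$ is trivial. Hence every $x_m$ is trivial, and $x=1$. ∎

**The number of examples.**

**Corollary 6.1.** *There are continuum many non-discrete Polish groups with two conjugacy classes, no two of which are topologically isomorphic.*

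*Proof.* Let $G$ be the limit of a tower, and let $L\le G$ be finitely generated and discrete. For large $n$ we have $L\le U_n$ and $L\cap V_n=\{1\}$, so $L$ embeds in the countable group $Q_n$. Thus $G$ contains only countably many isomorphism types of finitely generated discrete subgroups.

By the proof of Theorem 1.4, every finitely generated torsion free group is a discrete subgroup of the limit of a tower with two conjugacy classes. There are continuum many such finitely generated groups up to isomorphism, and the corollary follows. ∎

**Verbally complete groups.** A group $G$ is *verbally complete* if every non-trivial freely reduced word $w(x_1,\dots,x_k)$ defines a surjective map $G^k\to G$. Hull obtained finitely generated verbally complete quotients of countable acylindrically hyperbolic groups [Hull, Theorem 1.11]. Theorem 1.2 gives a complete topological counterpart.

**Corollary 6.2.** *Every countable torsion free acylindrically hyperbolic group embeds, with open closure, in a non-discrete Polish group which is simple and verbally complete.*

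*Proof.* The group $G$ of Theorem 1.2 is simple, because it has two conjugacy classes. It contains an acylindrically hyperbolic group, and hence free groups of every finite rank [DGO]. So each non-trivial freely reduced word takes a non-trivial value in $G$. The set of values of a word contains $1$ and is invariant under conjugation, and is therefore all of $G$. ∎
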